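\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}

\begin{document}
\title{Online Group Steiner Forest:\\ The Optimal Exponent, Without Tree Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In online group Steiner forest, pairs of vertex sets arrive one at a time, and each pair must be connected when it arrives. The known algorithms reduce the problem to trees. On $n$-vertex graphs with $r$ requests they achieve a competitive ratio of $O(\log^5 n\log r)$, while the known unconditional lower bound is roughly $\log n\log r$. We show that, for polynomially many requests, the optimal randomized ratio is $\log^{4\pm o(1)}n$.

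Our first result is an algorithm for general graphs with ratio $O(\log^3 n\cdot\log r\cdot(\log\log n)^3)$. It replaces the tree embedding by a hierarchy of walks that loses only a constant factor in cost. The main step is a general theorem on maintaining a fractional solution in a hierarchy of depth $h$ by rebuilding subtrees, with overhead $O(\log^2 h)$ rather than $h$.

Our second result is a lower bound of $\log^{4-o(1)}n$ for every randomized algorithm, regardless of its running time. It holds already on hierarchically separated trees. Thus general graphs are, up to lower-order factors, no harder than trees.
\end{abstract}

\section{Introduction}

Many online algorithms are obtained by embedding the input into a random hierarchically separated tree (HST) \cite{Bar96,FRT04} and solving the problem there. The competitive ratio is then multiplied by the distortion of the embedding. Bartal, Fandina and Umboh \cite{BFU} studied this overhead when the points arrive online. They proved that the distortion must depend on the aspect ratio, and that for many problems the overhead can nevertheless be kept polylogarithmic in the number $k$ of terminals. It remains to ask, for a given problem, which of the resulting logarithms belong to the problem and which to the method.

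We answer this question for group Steiner forest, also called set connectivity, one of the main applications in \cite{BFU}. The problem was introduced by Alon et al.\ \cite{AAABN06}, and it contains Steiner forest, set cover, non-metric facility location and group Steiner tree. Chekuri, Even, Gupta and Segev \cite{CEGS11} gave the first polylogarithmic approximation and asked for an online algorithm. Naor, Panigrahi and Singh \cite{NPS11} found one, with ratio $O(\log^4 n\log r)$ on HSTs and $O(\log^5 n\log r)$ on general graphs. The framework of \cite{BFU} turns it into a ratio of $\tilde O(\log^6 k\log r)$. The best unconditional lower bound we know of is $\tilde\Omega(\log n\log r)$, inherited from set cover \cite{Levin26}. So for polynomially many requests, the exponent of $\log n$ was known to lie between $2$ and $6$. We show that it is $4$.

\paragraph{The model.}
An undirected graph $G$ with $n$ vertices and positive edge lengths is given in advance. Requests $(S_1,T_1),\dots,(S_r,T_r)$ arrive one by one, where $S_t$ and $T_t$ are vertex sets and $r$ is unknown. After request $t$, the edges bought so far must contain a path from some vertex of $S_t$ to some vertex of $T_t$. Purchases are irrevocable. An algorithm is $c$-competitive if, on every fixed request sequence, its expected cost is at most $c$ times the cost $\OPT$ of the cheapest feasible forest.

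\subsection{Our Results}

Our first main result improves even on the ratio that was known for HSTs.

\begin{theorem}\label{thm:ub}
Online group Steiner forest on general graphs has a randomized algorithm with competitive ratio $O(\log^3 n\cdot\log r\cdot(\log\log n)^3)$.
\end{theorem}

Our second main result is a matching lower bound. It needs no complexity assumption.

\begin{theorem}\label{thm:lb}
For all large $n$ there is an $n$-vertex HST on which every randomized online algorithm has competitive ratio at least $\log^{4-o(1)}n$, using at most $n^2$ requests, all of whose terminals are leaves.
\end{theorem}

\begin{corollary}
For every constant $c\ge2$, the optimal randomized competitive ratio with at most $n^c$ requests is $\log^{4\pm o(1)}n$, both on general graphs and on HSTs.
\end{corollary}

Two limitations should be noted. Our algorithm solves convex programs of size $n^{O(\log n)}$, and we do not claim polynomial running time. Also, Theorem~\ref{thm:ub} is stated in terms of $n$, so the bound of \cite{BFU} is still better when $k$ is very small. Since $k\le n$, Theorem~\ref{thm:lb} shows that the total exponent $7$ in that bound cannot be brought below $4$. We do not know whether $4$ is attainable in terms of $k$.

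\subsection{Our Techniques}

\paragraph{A hierarchy of walks.}
In an HST a connected solution pays again at each distance scale. We instead describe a walk by its approximate endpoints and midpoint, recursively. The scales then share one payment, and the approximate points cost only $O(\log n\log\log n)$ bits per unit length to specify. Recursive descriptions of this kind have been used offline \cite{CP05,GLL19}. The bound on the number of bits is the telescoping of ball sizes familiar from \cite{FRT04}.

\paragraph{Paying for resets.}
Online, the shared payment causes a new difficulty. When the fractional solution changes at some node of the hierarchy, the whole walk below that node has to be sampled again. We call this a reset. Accounting for each level separately loses a factor equal to the depth, which is the factor we set out to save. We use a potential that rewards a fractional solution for coming close to forcing a reset, and penalizes its relative entropy. The reward is not concave. However, the option to reset imposes a Carleson condition on it, and by the Carleson embedding theorem a small multiple of the entropy makes the potential concave. Each reset then lowers the maximum of the potential by a constant fraction of its cost. Entropic regularization is standard in online algorithms \cite{BCN14}. The concavity argument is in the spirit of the Bellman function method \cite{NTV01}.

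\paragraph{Lower bound.}
Each of the four logarithms has its own source. One is the critical branching process of Halperin and Krauthgamer \cite{HK03}. One is the random-subset gadget of set cover reductions \cite{LY94}. One is Korman's sequence of nested copies \cite{Kor04}. The fourth is specific to forests. Both sides of a request must be reached in the same component, so the probability of success is a square. We show that the sum of these squares over many depths is as small as the natural bound for a single depth.

The arguments of \cite{HK03,Kor04} hide the good solution by computational hardness. We hide it by a code. The requests of each round depend on one fresh symbol of the encoded message, so earlier purchases gain nothing from being correlated with the good solution. The two-server private information retrieval scheme of Dvir and Gopi \cite{DG16} provides a code that is short enough.

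\subsection{Other Related Work}

The rounding of flows on trees goes back to Garg, Konjevod and Ravi \cite{GKR00}, and was used online for group Steiner tree in \cite{AAABN06}. Grouping requests by the magnitude of their flow appears in \cite{CEGS11}. Unconditional lower bounds beyond $\log n$ for randomized online set cover are recent, and are due to Doron-Arad and Naor \cite{DN26} and Levin \cite{Levin26}. Copy tree embeddings \cite{HHZ21} and monotone embeddings \cite{CH26} relax the online embedding model in other ways, but have at least logarithmic overhead.

Two very recent preprints \cite{GSTa,GSTb} give almost tight and tight bounds for offline group Steiner tree. The first also avoids the reduction to trees, and the second also refers to the set systems of Grolmusz \cite{Gro00}. We do not use their results.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes notation and states two known facts. Section~\ref{sec:hier} builds the hierarchy. Section~\ref{sec:use} derives Theorem~\ref{thm:ub} from a general theorem on resets. Section~\ref{sec:lb} proves the lower bound, and Section~\ref{sec:frame} proves the theorem on resets.

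\section{Preliminaries}\label{sec:prelim}

\noindent{\bf Notation.}
We discard requests with $S_t\cap T_t\ne\emptyset$. Logarithms inside $O(\cdot)$ are taken to be at least $1$. The closed ball of radius $\rho$ around $v$ is $B(v,\rho)$. An HST is a rooted tree in which the edges from a node to its children have equal length, and lengths drop by a factor of at least $2$ along every downward path.

In a rooted forest, $v\preceq u$ means that $v$ lies in the subtree of $u$. For a vector $\mu$ indexed by the leaves, $\mu(u)=\sum_{\ell\preceq u}\mu(\ell)$. Given a positive vector $\pi$ on the leaves, put
\[
\Ent(\mu)=\sum_\ell\mu(\ell)\ln\frac{\mu(\ell)}{\pi(\ell)},\qquad
D(\mu'\|\mu)=\sum_\ell\Big(\mu'(\ell)\ln\frac{\mu'(\ell)}{\mu(\ell)}-\mu'(\ell)+\mu(\ell)\Big).
\]
The function $\Ent$ is convex, and $\Ent(\mu')=\Ent(\mu)+\langle\nabla\Ent(\mu),\mu'-\mu\rangle+D(\mu'\|\mu)$.

\begin{lemma}[Carleson embedding]\label{lem:carleson}
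Let $\mu>0$. Suppose that the node weights $\alpha(v)\ge0$ satisfy $\sum_{v\preceq u}\alpha(v)\le\mu(u)$ for every $u$. Then every vector $\delta$ on the leaves satisfies
\[
\sum_v\alpha(v)\Big(\frac{\delta(v)}{\mu(v)}\Big)^2\le4\sum_\ell\frac{\delta(\ell)^2}{\mu(\ell)}.
\]
\end{lemma}
\begin{proof}
Let $g(\ell)=\max_{v\succeq\ell}|\delta(v)|/\mu(v)$. The nodes with $|\delta(v)|/\mu(v)>\theta$ have total weight at most $\mu(\{g>\theta\})$, by the hypothesis applied to the topmost ones. Integrate against $2\theta\,d\theta$ and apply Doob's $L^2$ maximal inequality.
\end{proof}

\begin{theorem}[Matching vectors; \cite{Gro00}, see also \cite{DG16}]\label{thm:mv}
For every $K$ there are $d=\exp(O(\sqrt{\log K\log\log K}))$ and vectors $\bu_1,\bv_1,\dots,\bu_K,\bv_K\in\mathbb Z_6^d$ such that $\langle\bu_i,\bv_i\rangle=0$, and $\langle\bu_i,\bv_j\rangle\in\{1,3,4\}$ for $i\neq j$.
\end{theorem}

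By appending $0$ to each $\bu_i$ and $1$ to each $\bv_i$, we may assume that $\bv_i\not\equiv0\pmod2$.

\section{A Hierarchy of Walks}\label{sec:hier}

Fix a guess $\Lambda$ for $\OPT$. Delete the edges longer than $\Lambda$, and replace each remaining edge of length $\lambda$ by a path of $\lfloor n\lambda/\Lambda\rfloor+1$ unit edges. The new graph has $N=O(n^3)$ vertices, and a forest of cost at most $\Lambda$ becomes a forest with fewer than $2n$ unit edges. We buy an original edge once all its unit edges have been bought. This preserves connectivity between original vertices and costs at most $\Lambda/n$ per unit edge. In this section and the next, distances refer to the new graph. Put $h=\lceil\log_2(8n)\rceil$ and $\rho_j=2^j/h$.

\subsection{Construction}

\begin{definition}[Pieces and options]
A \emph{piece of level $0$} is an ordered pair $(a,b)$ of vertices with $d(a,b)\le1$. For $1\le j\le h$, a \emph{level-$j$ option} for a pair $(a,b)$ is a triple $(a',c,b')\in B(a,2^{j+1})^3$ such that $d(a,a')\le2\rho_j$, $d(b,b')\le2\rho_j$, and both $(a',c)$ and $(c,b')$ are pieces of level $j-1$. A \emph{piece of level $j$} is a pair that has a level-$j$ option.
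\end{definition}

The forest $\Tcal$ has one root for every piece of every level. A node of level $j\ge1$ has two children, left and right, for each of its options. They are labeled $(a',c)$ and $(c,b')$. Nodes are distinct even when their labels agree. The leaves are the nodes of level $0$.

To \emph{expand} a node $(a,b)$, choose one option, expand its two children, and add shortest paths from $a$ to $a'$ and from $b'$ to $b$. A leaf expands to its edge, if $a\ne b$. The result is a walk from $a$ to $b$ that visits the endpoints of all the nodes used. Its length $L_j$ at level $j$ satisfies $L_j\le2L_{j-1}+4\rho_j$. Hence
\begin{equation}\label{eq:len}
L_j\le2^j(1+4j/h)\le5\cdot2^j .
\end{equation}

For a leaf $\ell$, define the prior
\[
\pi(\ell)=\frac1{(h+1)N^2}\prod\frac1{2\,|B(a,2^{j+1})|^3},
\]
where the product is over the proper ancestors $(a,b)$ of $\ell$, and $j$ is the level of the ancestor. Then $\sum_\ell\pi(\ell)\le1$.

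\subsection{Fractional Solutions}

A vector $\mu\ge0$ on the leaves is \emph{balanced} if the two children of each option have equal mass. Put $x(u)=\mu(u)/2^{\lev(u)}$, which we regard as the expected number of times $u$ is used. For balanced $\mu$, the values $x(\text{left child})$ over the options of $u$ sum to $x(u)$.

The flow to a vertex set $Y$ is defined recursively. For a leaf, $f_Y(\ell)=x(\ell)$ if an endpoint of $\ell$ is in $Y$, and $f_Y(\ell)=0$ otherwise. For any other node,
\[
f_Y(u)=\min\Big\{x(u),\ \sum_{c\text{ child of }u}f_Y(c)\Big\}.
\]
We say that $\mu$ \emph{serves} $(S,T)$ if
\begin{equation}\label{eq:serve}
\sum_{u\text{ root}}\min\{f_S(u),f_T(u)\}\ge1 .
\end{equation}
The left side is concave and nondecreasing in $\mu$.

Fix a balanced vector $\mu_0$ with $0<\mu_0\le\pi/2$. A small multiple of the sum of the indicator vectors of all expansions of all roots will do. For a set of requests, let $\Pcal$ be the set of balanced $\mu\ge\mu_0$ that serve all of them. It is closed and convex.

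\begin{lemma}\label{lem:comp}
There is a number $M=O(n\log n\log\log n)$, depending only on $n$, such that if the requests have a solution of cost at most $\Lambda$, then some $\mu\in\Pcal$ has $\Ent(\mu)\le M$.
\end{lemma}
\begin{proof}
Turn each nontrivial tree of the solution into a closed walk, and pad the walk with stationary steps until its length is a power of two. The total length is less than $8n\le2^h$.

Consider one such walk $\gamma(0),\dots,\gamma(2^J)$. For each $j\le J$ and each multiple $t\in[0,2^J]$ of $2^j$, choose $z_{j,t}$ independently and uniformly from $B(\gamma(t),\rho_j)$. Note that $z_{0,t}=\gamma(t)$. Assign to the dyadic interval $[t,t+2^j]$ the pair $(z_{j,t},z_{j,t+2^j})$ and, for $j\ge1$, the triple
\[
(z_{j-1,t},\ z_{j-1,t+2^{j-1}},\ z_{j-1,t+2^j}).
\]
By the triangle inequality and induction on $j$, the pair is a piece of level $j$ and the triple is one of its options. We obtain a random expansion of a root that visits all of $\gamma$. The indicator vector of its leaves is balanced, and it serves every request that is satisfied by this tree. Let $\mu^*$ be the expectation of the sum of these vectors over all the trees. By concavity, $\mu^*$ serves all the requests.

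A leaf $\ell$ in the support of $\mu^*$ determines the walk, since the trees are disjoint. It also determines a unit step $\tau$ of that walk, through its left and right turns. Let $I_j(\tau)$ consist of the two ends and the midpoint of the level-$j$ interval containing $\tau$. The options above $\ell$ fix the variables $z_{j-1,t}$ for $t\in I_j(\tau)$, so
\[
\mu^*(\ell)\le\prod_{j=1}^J\prod_{t\in I_j(\tau)}|B(\gamma(t),\rho_{j-1})|^{-1}.
\]
If $(a,b)$ is the level-$j$ ancestor of $\ell$ and $t\in I_j(\tau)$, then $B(a,2^{j+1})\subseteq B(\gamma(t),2^{j+2})$. Therefore
\[
\ln\frac{2\mu^*(\ell)}{\pi(\ell)}\le O(\log n)+\sum_{j=1}^J\sum_{t\in I_j(\tau)}\lambda_j(\gamma(t)),
\qquad\text{where }\lambda_j(v)=\ln\frac{|B(v,2^{j+2})|}{|B(v,\rho_{j-1})|}.
\]
The two radii in $\lambda_j$ differ by the factor $8h$. By telescoping, $\sum_j\lambda_j(v)\le\lceil\log_2 8h\rceil\ln N$ for every $v$. If the closed walk is started at a uniformly random position, then each $\gamma(t)$ is uniformly distributed along it. So for some starting position, the right side of the last inequality averages to $O(\log n\log\log n)$ over $\tau$. Use such a position for each walk. The leaves belonging to one step have total mass $1$, and there are fewer than $8n$ steps. Finally, by convexity and $\mu_0\le\pi/2$,
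\[
\Ent(\mu^*+\mu_0)\le\sum_\ell\mu^*(\ell)\ln\frac{2\mu^*(\ell)}{\pi(\ell)}+\sum_\ell\mu_0(\ell)\ln\frac{2\mu_0(\ell)}{\pi(\ell)}=O(n\log n\log\log n).\qedhere
\]
\end{proof}

\section{Using the Hierarchy Online}\label{sec:use}

We maintain a \emph{capacity} $\nu(v)>0$ for each node $v$, starting from $\nu(v)=2\mu_0(v)$. A \emph{reset} at a node $u$, with respect to a vector $\mu$, sets $\nu(v)=2\mu(v)$ for all $v\preceq u$. Its cost is $\mu(u)$. The following theorem is proved in Section~\ref{sec:frame}.

\begin{theorem}\label{thm:reset}
Consider a finite rooted forest with at most $h+1$ levels, and positive vectors $\pi,\mu_0$ on its leaves with $\sum_\ell\pi(\ell)\le1$. Closed convex sets $\Pcal_1\supseteq\Pcal_2\supseteq\cdots$ of vectors $\mu\ge\mu_0$ arrive online, and each contains a point with $\Ent(\mu)\le M$, where $M\ge1$.

There is a deterministic algorithm that responds to $\Pcal_t$ with finitely many resets, each with respect to a point of $\Pcal_t$, after which some $\mu\in\Pcal_t$ satisfies $\mu(v)\le\nu(v)$ for all nodes $v$. The total cost of all resets is $O(M\log^2h)$.
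\end{theorem}

We apply it with $\Pcal_t$ the set defined by the requests seen so far.

\subsection{Online Rounding}

Let $\bar r\ge2$ be an upper bound on the number of requests. Put
\[
y(v)=\nu(v)/2^{\lev(v)},\qquad H=3h+1,\qquad L=\lceil16\ln\bar r\rceil,\qquad I=\lceil\log_2(2(h+1)N^2)\rceil .
\]
The algorithm keeps a random forest of \emph{copies} of nodes of $\Tcal$. New copies of a node $u$ are created only when $u$ or an ancestor has just been reset, so the capacities below $u$ then come from one balanced vector. A new copy is expanded at random. At a node $v$ we choose an option with probability $y(c)/y(v)$, where $c$ is either child of the option, and we create one copy of each of its two children. The resulting walk is bought. Resets are handled as follows.

\begin{enumerate}
\item \emph{Reset at a root $u$.} Discard all copies of $u$, with their descendants. Then do the following independently, $L$ times for each $i\in\{0,\dots,I\}$ with $2^{-i}\le y(u)$. With probability $2^{-i}$, create a \emph{batch} of $\lceil2H\,2^iy(u)\rceil$ copies of $u$ and expand them independently.
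\item \emph{Reset at a node $u$ with parent $v$.} Do the following independently for each copy of $v$. Discard its children that are copies of $u$, with their descendants. Give it a Poisson number of new copies of $u$, with mean $y(u)/y(v)$. Expand each of them, and buy a shortest path from the first endpoint of $v$ to the first endpoint of $u$.
\end{enumerate}

We start by performing step 1 at every root. Discarding a copy does not undo any purchase. So the endpoints of every current copy are connected, by bought edges, to the first endpoint of its root.

The resets depend only on the requests. Hence the subtrees below incomparable copies are independent, with laws that depend only on their nodes. A copy of $v$ has two kinds of children. At most two come from the option drawn at its creation. In addition, for each child $c$ that has been reset since then, there is an independent Poisson number of copies of $c$. In either case the expected number of its children that are copies of $c$ is $y(c)/y(v)$.

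\begin{lemma}\label{lem:cost}
A reset of cost $\mu(u)$ buys $O(LIH)\,\mu(u)$ unit edges in expectation. The initialization buys $O(LIH)$.
\end{lemma}
\begin{proof}
A root $u$ has at most $3HL(I+1)y(u)$ copies in expectation. Multiplying the ratios $y(c)/y(v)$ along a path extends this bound to all nodes. By \eqref{eq:len}, a new copy of $u$ costs at most $5\cdot2^{\lev(u)}$, and attaching it costs at most $4\cdot2^{\lev(u)}$. It remains to note that $2^{\lev(u)}y(u)=2\mu(u)$ after the reset, and that $\mu_0$ has total mass at most $1$.
\end{proof}

Now let $\mu\le\nu$ be the point given by Theorem~\ref{thm:reset}, and let $f_Y$ be its flows. A copy \emph{reaches} $Y$ if some leaf copy in its subtree has an endpoint in $Y$.

\begin{lemma}\label{lem:hit}
A copy of a level-$j$ node $u$ reaches $Y$ with probability at least $\phi(u)/(3j+1)$, where $\phi(u)=f_Y(u)/y(u)\in[0,1]$.
\end{lemma}
\begin{proof}
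This is clear for $j=0$. For $j\ge1$ we have $\sum_c\phi(c)\,y(c)/y(u)\ge\phi(u)$, summing over the children $c$ of $u$. Choose weights $0\le w_c\le\phi(c)$ such that the total weight $Z$ of the children of the copy has $\E Z=\phi(u)\le1$.

Write $Z=Z_1+Z_2$ according to the two kinds of children. The summands are independent, $Z_1\le2$, and $\operatorname{Var}Z_2\le\E Z_2$. Thus
\[
\E Z^2\le2\E Z_1+\E Z_2+\E Z_2\,(2\E Z_1+\E Z_2)\le3\E Z .
\]
Let $s=3j-2$. By induction, given its children, the copy reaches $Y$ with probability at least $1-e^{-Z/s}\ge Z/(s+Z)$. By Cauchy--Schwarz,
\[
\E\frac Z{s+Z}\ge\frac{(\E Z)^2}{s\E Z+\E Z^2}\ge\frac{\phi(u)}{s+3}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:succ}
The current request $(S,T)$ is satisfied with probability at least $1-\bar r^{-2}$.
\end{lemma}
\begin{proof}
For a root $u$, let $\theta_u=\min\{1,f_S(u),f_T(u)\}$. There are at most $2^{I-1}$ roots. By \eqref{eq:serve}, the roots with $\theta_u\ge2^{-I}$ have $\sum\theta_u\ge1/2$. For such a root, choose $i\in\{0,\dots,I\}$ with $\theta_u/2\le2^{-i}\le\theta_u$. Then $2^{-i}\le y(u)$. By Lemma~\ref{lem:hit}, a batch with index $i$ misses each of $S$ and $T$ with probability at most $e^{-2}$. It therefore connects them with probability at least $1/2$. So each of the $L$ trials at $u$ succeeds with probability at least $\theta_u/4$. All trials are independent, and they all fail with probability at most $e^{-L/8}\le\bar r^{-2}$.
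\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
We work in phases. Initially $\bar r=2$, and $\Lambda$ is the length of a shortest path from $S_1$ to $T_1$. A phase runs the algorithm above on its own requests. If the index $t$ of the current request exceeds $\bar r$, we square $\bar r$. If $\Pcal_t$ has no point with $\Ent(\mu)\le M$, we double $\Lambda$. In either case a new phase begins with the current request. By Lemma~\ref{lem:comp}, $\Lambda\le2\OPT$ at all times. Also $\bar r\le\max\{2,r^2\}$.

By Theorem~\ref{thm:reset} and Lemma~\ref{lem:cost}, the expected cost of a phase is
\[
\frac\Lambda n\cdot O(LIH)\cdot O(M\log^2h)=O\big(\Lambda\log\bar r\cdot\log^3n\,(\log\log n)^3\big).
\]
The product $\Lambda\log\bar r$ doubles from each phase to the next, so the sum is dominated by the last phase.

If request $t$ is left unsatisfied, we buy a shortest path from $S_t$ to $T_t$ in $G$, at cost at most $\OPT$. By Lemma~\ref{lem:succ} this has probability at most $t^{-2}$. These paths add $O(\OPT)$ in expectation.
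\end{proof}

\section{Lower Bound on HSTs}\label{sec:lb}

By Yao's principle, it suffices to give a distribution on request sequences that is hard for every deterministic algorithm. In this section $h$ is a large integer, and the requests come in $K=h^5$ rounds.

\subsection{A Test That Reads One Symbol}

Let $\F$ be a field of characteristic $3$ with $200h^2\le|\F|<600h^2$. Take the vectors of Theorem~\ref{thm:mv}, so that $d=h^{o(1)}$. Put $W=\F_2^d$, $q=|W|$ and $\Sigma=\F\times\F^d$. We reduce vectors modulo $2$ in exponents and in $W$, and modulo $3$ in $\F$. Following \cite{DG16}, encode a \emph{secret} $m\in\F^K$ by the labeling
\[
\sigma_m:W\to\Sigma,\qquad\sigma_m(w)=\sum_{i=1}^Km_i(-1)^{\langle\bu_i,w\rangle}(1,\bu_i).
\]
For a round $t$, define $\xi_t:\Sigma\to\F$ by $\xi_t(a_0,\mathbf a)=a_0-\langle\mathbf a,\bv_t\rangle$. Then
\begin{align}
\xi_t(\sigma_m(w))+\xi_t(\sigma_m(w+\bv_t))
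&=\sum_im_i(-1)^{\langle\bu_i,w\rangle}\big(1-\langle\bu_i,\bv_t\rangle\big)\big(1+(-1)^{\langle\bu_i,\bv_t\rangle}\big)\notag\\
&=2(-1)^{\langle\bu_t,w\rangle}m_t .\label{eq:pir}
\end{align}
Indeed, for $i\ne t$ the product $\langle\bu_i,\bv_t\rangle$ is odd or is $1$ modulo $3$.

\begin{definition}[Test]
The \emph{round-$t$ test} with secret $m$ chooses $w\in W$ and a subset $X\subseteq\F$, independently and uniformly. Let $w'=w+\bv_t\neq w$ and $s=2(-1)^{\langle\bu_t,w\rangle}m_t$. The test \emph{selects} the pairs $(w,a)$ with $\xi_t(a)\in X$, and the pairs $(w',a)$ with $s-\xi_t(a)\notin X$.
\end{definition}

The test depends on $m$ only through $m_t$. Each pair in $W\times\Sigma$ is selected with probability $1/q$. By \eqref{eq:pir}, exactly one of $(w,\sigma_m(w))$ and $(w',\sigma_m(w'))$ is selected.

\subsection{The Instance}

\paragraph{Constructing the tree.}
A \emph{basic tree} has depth $2h$, and the children of each internal node are indexed by $W\times\Sigma$. We identify a node with the edge above it, which has length $q^{-j}$ at depth $j$. In particular, the root has an edge of length $1$ above it. We combine basic trees as follows.
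\begin{itemize}
\item A \emph{component} is a center vertex with two basic trees attached, left and right.
\item A \emph{block} is a disjoint union of components indexed by $\Sigma^h$.
\item An \emph{instance} is a disjoint union of blocks indexed by $W\times\Sigma$.
\end{itemize}
The HST consists of $2^h$ instances, indexed by $\{0,1\}^h$, and a root joined to all the centers. Each root edge is longer than all non-root edges together. Every request will be satisfiable without root edges, so we may assume that the algorithm never buys one. The number of vertices is $n=2^{h^{1+o(1)}}$. Put $U=q|\Sigma|^h$.

\paragraph{The hidden solution.}
Choose independent uniform secrets $m^{(0)},\dots,m^{(2h-1)}$ and $m^{\rm out}$. The \emph{honest subtree} of a basic tree contains the root. With each of its nodes at depth $j<2h$, it contains the children $(w,\sigma_{m^{(j)}}(w))$ for all $w\in W$. Its cost is $2h+1$. The \emph{honest solution} of an instance consists of the honest subtrees of all basic trees in the blocks $(w,\sigma_{m^{\rm out}}(w))$, $w\in W$. Its cost is at most $6hU$.

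\paragraph{Constructing a request of round $t$.}
All random choices below are independent given the secrets.

The \emph{group below} a leaf is the leaf itself. To form the group below an internal node of depth $j$, run the round-$t$ test with secret $m^{(j)}$, and take the union of the groups below the selected children. By induction, the group below an honest node contains an honest leaf.

To form a \emph{block request}, choose $j\in\{0,\dots,h-1\}$, $w_1,\dots,w_j\in W$ and $z\in\Sigma^h$ uniformly. For each $a\in\Sigma^j$, consider the component $z+(a,0,\dots,0)$. Let $\alpha_a^L$ and $\alpha_a^R$ be the nodes with address $(w_1,a_1),\dots,(w_j,a_j)$ in its left and right trees. Add the group below $\alpha_a^L$ to $S$, and the group below $\alpha_a^R$ to $T$. Different $a$ use different components. One of the addresses is honest, so the honest subtrees of the block satisfy the request.

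To form an \emph{instance request}, run the round-$t$ test with secret $m^{\rm out}$. Draw a block request in each selected block, and take the union of the sets $S$ and the union of the sets $T$. The honest solution always satisfies this request.

\subsection{Edges Bought Before a Round}

Fix a round $t$ and a set $F$ of edges of one instance. A node $v$ \emph{succeeds} if $v\in F$ and some leaf of the group below $v$ is joined to $v$ by $F$. A block \emph{succeeds} if both $\alpha_a^L$ and $\alpha_a^R$ succeed for some $a$. If $F$ satisfies an instance request, then some selected block succeeds.

Let $p(v)$ and $p(\beta)$ be the success probabilities of a node $v$ and a block $\beta$, given the secrets. In this subsection $F$ is fixed, and $\E$ is taken over the $t$-th symbols of the secrets. Define
\[
\psi(p)=-2\ln(1-p/2),\qquad\chi(p)=\psi(p)+p^2/4 .
\]
On $[0,1]$ we have $p\le\psi(p)\le2p$. The function $\chi$ is increasing, convex, $3$-Lipschitz and at most $2$. Comparing power series gives $\chi(p)\le-\ln(1-p)$.

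\begin{lemma}\label{lem:step}
Every internal node $v\in F$ satisfies $\E\chi(p(v))\le\frac1q\sum_{c\text{ child of }v}\E\psi(p(c))+3/|\F|$.
\end{lemma}
\begin{proof}
Condition on the secrets of the deeper levels, which fixes the values $p(c)$, and on the choice of $w$ in the test at $v$. The value $s$ is still uniform in $\F$. Let $C_w$ be the set of children in $\{w,w'\}\times\Sigma$, and let $\theta$ be the success probability of $v$ given also $s$. We claim that
\begin{equation}\label{eq:pair}
\E_s\chi(\theta)\le\frac12\sum_{c\in C_w}\psi(p(c))+\frac3{|\F|}.
\end{equation}
The lemma follows by averaging over $w$ and using the convexity of $\chi$.

If $\sum_{c\in C_w}p(c)\ge4$, then \eqref{eq:pair} holds because $\chi\le2$. Otherwise, for $b\in\F$ put
\[
y_b=1-\prod_{a:\,\xi_t(a)=b}(1-p(w,a)),\qquad y'_b=1-\prod_{a:\,s-\xi_t(a)=b}(1-p(w',a)).
\]
Let $e=\frac14\sum_by_by'_b$. Averaging over $X$,
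\[
1-\theta=\prod_b\Big(1-\frac{y_b+y'_b}2\Big)\ge\prod_b\Big(1-\frac{y_b}2\Big)\Big(1-\frac{y'_b}2\Big)-e\ge\prod_{c\in C_w}\Big(1-\frac{p(c)}2\Big)-e .
\]
The last step uses $\frac{1+\prod z_i}2\ge\prod\frac{1+z_i}2$ for $z_i\in[0,1]$. By the properties of $\chi$, it follows that $\chi(\theta)\le\frac12\sum_{c\in C_w}\psi(p(c))+3e$. Changing $s$ shifts the sequence $y'$, so $\E_se=(\sum_by_b)(\sum_by'_b)/(4|\F|)\le1/|\F|$.
\end{proof}

\begin{lemma}\label{lem:block}
Every block $\beta$ satisfies $\E\,p(\beta)\le84\cost(F\cap\beta)/(h^3|\Sigma|^h)$.
\end{lemma}
\begin{proof}
Consider one basic tree, in which $F$ has cost $c$. Summing over the nodes $v\in F$ of depth $j$, put
\[
N_j=q^{-j}\sum_v1,\qquad P_j=q^{-j}\sum_v\E\psi(p(v)),\qquad Q_j=q^{-j}\sum_v\E\,p(v)^2 .
\]
Then $\sum_jN_j=c$ and $P_{2h}\le2N_{2h}$. By Lemma~\ref{lem:step},
\begin{equation}\label{eq:rec}
P_j+Q_j/4\le P_{j+1}+3N_j/h^2 .
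\end{equation}

We first apply \eqref{eq:rec} to the lower half of the tree. For every $\lambda$ we have $p^2\ge\psi(p)^2/4\ge(2\lambda\psi(p)-\lambda^2)/4$, and so $Q_j/4\ge\lambda P_j/8-\lambda^2N_j/16$. For $j=2h-i$ with $1\le i\le h$, take $\lambda=8(2i+1)/i^2\le24/i$. This gives
\[
(i+1)^2P_{2h-i}\le i^2P_{2h-i+1}+39N_{2h-i}.
\]
Summing over $i$ yields $P_h\le39c/h^2$.

Next we sum \eqref{eq:rec} over the upper half, and obtain
\[
\sum_{j<h}Q_j\le4\,(P_h+3c/h^2)\le168c/h^2 .
\]
Finally, $p(\beta)$ is at most the average, over $j,w_1,\dots,w_j,z$, of
\[
\sum_ap(\alpha_a^L)\,p(\alpha_a^R)\le\frac12\sum_a\big(p(\alpha_a^L)^2+p(\alpha_a^R)^2\big).
\]
Given $j$, each node of depth $j$ appears in this sum with probability $q^{-j}|\Sigma|^{-h}$. Hence $\E\,p(\beta)$ is at most $\frac1{2h|\Sigma|^h}$ times the sum of $\sum_{j<h}Q_j$ over the basic trees of $\beta$.
\end{proof}

\subsection{Forcing New Purchases}

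Each round consists of $r_0=2^{6h+3}n$ instance requests, independent given the secrets. Put $\Gamma=h^4U/10^4$. The next lemma allows the new edges $F'$ to depend on everything revealed in the round.

\begin{lemma}\label{lem:round}
Fix $F$ with $\cost(F)\le\Gamma$. With probability at least $1/2$ over the $t$-th symbols of the secrets and the requests of round $t$, every $F'$ such that $F\cup F'$ satisfies these requests has $\cost(F')>U/32$.
\end{lemma}
\begin{proof}
Consider the test that selects the blocks. For $w\in W$, let $C_w$ be the set of blocks in $\{w,w'\}\times\Sigma$. Call a block $\beta$ \emph{heavy} if $p(\beta)>1/4$, where $p$ refers to $F$. Call $w$ \emph{bad} if
\begin{enumerate}
\item[(i)] $\sum_{\beta\in C_w}p(\beta)>h$, or
\item[(ii)] there are heavy blocks $(w,a)$ and $(w',a')$ with $\xi_t(a)+\xi_t(a')=s$.
\end{enumerate}
Take $w$ uniformly at random. By Lemma~\ref{lem:block}, the sum in (i) has expectation at most $168\Gamma/(h^3U)<h/50$. So (i) has probability at most $1/50$. If (i) fails, then $C_w$ contains at most $4h$ heavy blocks, and these form at most $4h^2$ candidate pairs for (ii). Since $s$ is uniform and independent of the values $p(\beta)$, (ii) then has probability at most $4h^2/|\F|\le1/50$. By Markov's inequality, with probability at least $0.84$ over the secrets, at most a quarter of the $w$ are bad. Fix such secrets.

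Now fix any $F'$ with $\cost(F')\le U/32$. A block request \emph{visits} the nodes $\alpha_a^L,\alpha_a^R$ and all the nodes selected by tests below them. It visits a given node of depth $i$ with probability at most $q^{-i}|\Sigma|^{-h}$. So the probability $\tau(\beta)$ that the request in $\beta$ visits a node of $F'$ is at most $\cost(F'\cap\beta)/|\Sigma|^h$. Under $F\cup F'$, the block $\beta$ succeeds with probability at most $p(\beta)+\tau(\beta)$.

The average over $w$ of $\sum_{\beta\in C_w}\tau(\beta)$ is at most $2\cost(F')/U\le1/16$. So at least half of all $w$ are not bad and have $\sum_{\beta\in C_w}\tau(\beta)\le1/4$. Consider such a $w$. Because (ii) fails, no heavy block is selected with probability at least $2^{-4h}$ over $X$. In that event the selected blocks succeed independently, each with probability at most $1/2$, and these probabilities sum to at most $h+1/4$. As $1-z\ge4^{-z}$ on $[0,1/2]$, they all fail with probability at least $2^{-2h-1}$.

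Thus $F\cup F'$ fails one instance request with probability at least $2^{-6h-2}$. It satisfies all $r_0$ requests with probability at most $e^{-2n}$. There are at most $2^n$ sets $F'$, so a union bound gives failure probability at most $0.16+2^ne^{-2n}<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Choose $b\in\{0,1\}^h$ uniformly. Divide the $h^5$ rounds into stages $i=0,\dots,h-1$ of $h^4$ rounds each. In stage $i$, an instance is \emph{alive} if its index begins with $b_1,\dots,b_i$. Each instance request is presented as the union of its images in all the alive instances. The honest solution in instance $b$ satisfies every request, so $\OPT\le6hU$.

Fix a deterministic algorithm. At the start of round $t$, let $F$ be the set of edges of an instance whose image has been bought in at least one alive instance. Earlier rounds do not involve the $t$-th symbols of the secrets, so $F$ is independent of these symbols. Define $F'$ in the same way from the purchases made during the round. Then $F\cup F'$ satisfies the instance requests of the round. By Lemma~\ref{lem:round}, as long as the cost in the alive instances is at most $\Gamma$, each round increases it by more than $U/32$ with conditional probability at least $1/2$.

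Since $32\Gamma/U<h^4/4$, at the end of each stage the cost in the alive instances exceeds $\Gamma$ with probability at least $1/2$. The bit $b_{i+1}$ is independent of everything revealed so far. So the half of the alive instances that it excludes carries expected cost at least $\Gamma/4$. These halves are disjoint for different stages. The expected total cost is therefore at least $h\Gamma/4=\Omega(h^4)\cdot6hU$.

The number of requests is $h^5r_0\le n^2$, because $n\ge|\F|^h$. Finally, $h=\log^{1-o(1)}n$. Other values of $n$ are obtained by attaching unused leaves to the root.
\end{proof}

\section{A General Framework for Paying for Resets}\label{sec:frame}

In this section we prove Theorem~\ref{thm:reset}. Let $p=O(\log h)$ be the least positive integer with
\[
(p+1)(h+1)2^{-p}\le1/8,
\]
and put $C=9(p+1)^2$.

\paragraph{The potential.}
Given the capacities $\nu$ and a vector $\mu>0$, define recursively
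\begin{equation}\label{eq:dp}
\Phi_u(\mu)=\min\Big\{\mu(u),\ \ \mu(u)\Big(\frac{\mu(u)}{\nu(u)}\Big)^p+\sum_{c\text{ child of }u}\Phi_c(\mu)\Big\}.
\end{equation}
Let $\Phi=\sum_{u\text{ root}}\Phi_u$, and
\[
\Psi(\mu)=\Phi(\mu)-C\Ent(\mu),\qquad V=\max_{\mu\in\Pcal_t}\Psi(\mu).
\]
The maximum exists, since $\Psi$ is continuous and tends to $-\infty$ as $\mu$ grows. A node is \emph{tight} at $\mu$ if the first term in \eqref{eq:dp} is at most the second. A node $u$ that is not tight has $\mu(u)<\nu(u)$.

\paragraph{Description of the algorithm.}
When $\Pcal_t$ arrives, find a maximizer $\mu$ of $\Psi$ over $\Pcal_t$. If no node is tight at $\mu$, stop. Otherwise reset all the topmost tight nodes with respect to $\mu$, and repeat.

\subsection{Analysis}

Unrolling \eqref{eq:dp} shows that $\Phi=\min_AF_A$. Here $A$ ranges over the antichains of the forest, and
\[
F_A(\mu)=\sum_vw_A(v)\mu(v),\qquad
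w_A(v)=\begin{cases}1&\text{if }v\in A,\\0&\text{if $v$ is strictly below a node of }A,\\(\mu(v)/\nu(v))^p&\text{otherwise.}\end{cases}
\]
If $A$ attains the minimum at $\mu$, then
\begin{equation}\label{eq:car}
\sum_{v\preceq u}w_A(v)\mu(v)\le\mu(u)\qquad\text{for every node }u.
\end{equation}
Indeed, the left side is $0$ if $u$ is strictly below $A$, and is $\Phi_u(\mu)$ otherwise.

\begin{lemma}\label{lem:concave}
For all capacities $\nu$, the function $\Phi-4(p+1)^2\Ent$ is concave on positive vectors.
\end{lemma}
\begin{proof}
Let $A$ attain the minimum at $\mu$. By \eqref{eq:car} and Lemma~\ref{lem:carleson}, the second derivative of $F_A$ at $\mu$ in a direction $\delta$ is at most
\[
p(p+1)\sum_vw_A(v)\mu(v)\Big(\frac{\delta(v)}{\mu(v)}\Big)^2\le4p(p+1)\sum_\ell\frac{\delta(\ell)^2}{\mu(\ell)}.
\]
The last sum is the second derivative of $\Ent$. So, along any segment, $\Phi-4(p+1)^2\Ent$ is touched from above at each point by a smooth function whose second derivative at that point is negative. Consequently its difference with a chord has no interior minimum, and it is concave.
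\end{proof}

\begin{lemma}\label{lem:drop}
An iteration whose resets have total cost $m$ decreases $V$ by at least $3m/8$.
\end{lemma}
\begin{proof}
Let $\mu$ be the maximizer and $A$ the set of topmost tight nodes, so that $m=\sum_{u\in A}\mu(u)$. Call a node \emph{inner} if it lies in the subtree of a node of $A$. Let $\Phi^{\rm out}(\mu')$ be the sum of $\mu'(v)^{p+1}/\nu(v)^p$ over the other nodes $v$. The resets do not change this function. Write $\tilde\Phi$ and $\tilde\Psi$ for the functions after the resets.

Fix $\mu'\in\Pcal_t$, and put $\delta=\mu'-\mu$ and $D=D(\mu'\|\mu)$. We must show that $\tilde\Psi(\mu')\le V-3m/8$.

\emph{Before the resets.} Only inner nodes are tight at $\mu$, so $\Phi=\Phi^{\rm out}+\sum_{u\in A}\Phi_u$ in a neighborhood of $\mu$. The second summand is a minimum of finitely many smooth functions. Its one-sided derivative in the direction $\delta$ is therefore $\langle g,\delta\rangle$, where $g\ge0$ is the gradient at $\mu$ of the inner terms of $F_{A'}$, for some minimizing antichain $A'$. Since $\mu$ maximizes $\Psi$ over a convex set,
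\begin{equation}\label{eq:opt}
\langle\nabla\Phi^{\rm out}(\mu)-C\nabla\Ent(\mu),\delta\rangle\le-\langle g,\delta\rangle .
\end{equation}
We have $g(\ell)\le(p+1)\sum w_{A'}(v)$, where the sum is over the inner nodes $v\succeq\ell$. Squaring and using \eqref{eq:car} twice,
\[
\sum_\ell\mu(\ell)g(\ell)^2\le2(p+1)^2\sum_{u\text{ inner}}w_{A'}(u)\sum_{v\preceq u}w_{A'}(v)\mu(v)\le2(p+1)^2m .
\]
Because $z\ln z-z+1\ge(1-z)^2/2$ on $[0,1]$, the negative part of $\delta$ satisfies $\sum_\ell\delta_-(\ell)^2/\mu(\ell)\le2D$. By Cauchy--Schwarz,
\begin{equation}\label{eq:g}
-\langle g,\delta\rangle\le2(p+1)\sqrt{mD}\le m/4+4(p+1)^2D .
\end{equation}

\emph{After the resets.} Each inner node now has $\mu(v)/\nu(v)=1/2$. For an inner node $u$, the second term of \eqref{eq:dp} is thus at most $(h+1)2^{-p}\mu(u)\le\mu(u)/8$. For the other nodes that term has not increased. So no node is tight at $\mu$ any more, $\tilde\Phi$ is smooth near $\mu$, and
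\begin{equation}\label{eq:val}
\tilde\Psi(\mu)\le V-7m/8 .
\end{equation}
Moreover $\nabla\tilde\Phi(\mu)=\nabla\Phi^{\rm out}(\mu)+\tilde g$, where $\tilde g$ is supported on the inner leaves and $0\le\tilde g\le(p+1)(h+1)2^{-p}\le1/8$. Since $z\le2+(z\ln z-z+1)$ for all $z\ge0$, the inner leaves have total mass at most $2m+D$ under $\mu'$. Hence
\begin{equation}\label{eq:gt}
\langle\tilde g,\delta\rangle\le m/4+D/8 .
\end{equation}

\emph{Combining the estimates.} Lemma~\ref{lem:concave}, applied to the new capacities, gives
\[
\tilde\Psi(\mu')\le\tilde\Psi(\mu)+\langle\nabla\tilde\Phi(\mu)-C\nabla\Ent(\mu),\delta\rangle-\big(C-4(p+1)^2\big)D .
\]
By \eqref{eq:opt}--\eqref{eq:gt}, the right side is at most
\[
V-\frac{7m}8+\frac m4+\frac m4+\Big(4(p+1)^2+\frac18-5(p+1)^2\Big)D\le V-\frac{3m}8 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reset}]
We have $0\le\Phi(\mu)\le\sum_\ell\mu(\ell)$. Also $z-Cz\ln(z/\pi(\ell))\le C\pi(\ell)$ for all $z>0$. Hence $V\le C$ at the start. At all times $V\ge-CM$, because $\Pcal_t$ contains a point with $\Ent(\mu)\le M$.

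The arrival of a smaller set cannot increase $V$. By Lemma~\ref{lem:drop}, the total cost of the resets is at most $\frac83C(M+1)=O(M\log^2h)$. Each reset costs at least $\min_\ell\mu_0(\ell)>0$, so there are finitely many. When the algorithm stops, no node is tight, and the current maximizer $\mu\in\Pcal_t$ satisfies $\mu(v)<\nu(v)$ for every node $v$.
\end{proof}

\end{document}
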